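\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rnk}{\mathrm{rank}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\mathrm{cap}}

\allowdisplaybreaks

\title{The Size of Near-Optimal Robust Sparsifiers\\ for Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A robust sparsifier for matroid intersection is a subset of the elements that approximately preserves the optimum, whatever elements are added afterwards. For matroids of rank $r$, the ratio $3/2+\eps$ can be obtained with $O(r/\eps)$ elements [Huang and Sellier, 2024]. For bipartite matching, and more generally for linear matroids, $r^2$ elements preserve the optimum exactly. For general matroids, the cost of a near-optimal ratio was only known to lie between $r^{1+\Omega(1/\log\log r)}$ and $2^{O(r)}$.

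We show that the optimal size of a $(1+\eps)$-robust sparsifier is $2^{\Theta(\sqrt r)}$ whenever $\log r/\sqrt r\le\eps\le 1/(24\log r)$, and that it is $2^{\Theta(r)}$ for $\eps=0$. Even the constant ratio $1.001$ requires size $2^{r^{1/O(\log^* r)}}$, which exceeds every quasi-polynomial. The lower bounds are unconditional, and they hold for the number of bits used by randomized one-way protocols and single-pass streaming algorithms. The upper bound is a deterministic single-pass algorithm. To our knowledge, it is the first to beat the greedy ratio $2$ in adversarial order with memory subexponential in the rank.

For efficient algorithms we obtain sharp thresholds. With $2^{o(r)}$ oracle queries, a sparsifier of ratio $3/2-\eps$ or a single-pass algorithm of ratio $2-\eps$ must keep a constant fraction of all the elements, even for laminar matroids.
\end{abstract}

\section{Introduction}

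Given two matroids $\M_1$ and $\M_2$ on a ground set $V$, the matroid intersection problem asks for a largest set that is independent in both. It contains bipartite matching, and Edmonds~\cite{Edmonds70} showed that it has the same kind of min-max theorem. When $V$ is distributed or arrives as a stream, the basic task is to discard most elements before the rest of the input is known. For $X\subseteq V$, let $\mu(X)$ be the maximum size of a common independent subset of $X$.

\begin{definition}\label{def:robust}
Let $V_A\subseteq V$ and $\alpha\ge1$. A set $H\subseteq V_A$ is an \emph{$\alpha$-robust sparsifier} of $V_A$ if $\alpha\cdot\mu(H\cup V_B)\ge\mu(V_A\cup V_B)$ for every $V_B\subseteq V$. We write $f(r,\eps)$ for the least integer such that, in any two matroids of rank at most $r$, every set $V_A$ has a $(1+\eps)$-robust sparsifier with at most $f(r,\eps)$ elements.
\end{definition}

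Huang and Sellier~\cite{HS24} generalized the edge-degree constrained subgraphs of Bernstein and Stein~\cite{BS15,AB19} to matroids. Their \emph{density-constrained subsets} are $(3/2+\eps)$-robust sparsifiers of size $O(r/\eps)$, computable in polynomial time. Already for bipartite matching, a ratio below $3/2$ requires size $r^{1+\Omega(1/\log\log r)}$~\cite{GKK12}. At near-linear size, then, matroid intersection behaves like matching.

This paper asks what it costs to go further. For matching the cost is at most quadratic, since one can keep the whole graph. The same holds for two matroids represented over a common field: if an element $e$ has vectors $a_e$ and $b_e$, it suffices to keep elements whose tensors $a_e\otimes b_e$ span all the others. This is the idea behind representative sets~\cite{Lovasz77,Marx09}. For general matroids the known bound is $2^{O(r)}$~\cite{HW23,FNSZ22}. As far as we know, no smaller sparsifier of ratio $1+\eps$ was available, and no lower bound was known beyond the one for graphs.

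\paragraph*{Structural Results for Near-Optimal Sparsifiers}

We improve both bounds, and they meet at an exponent $\sqrt r$. Logarithms are in base $2$.

\begin{restatable}{theorem}{upperthm}\label{thm:upper}
For $0<\eps\le1$ we have $f(r,\eps)\le 2^{O(\sqrt r)}\cdot r^{O(1/\eps)}$.
\end{restatable}

\begin{restatable}{theorem}{lowerthm}\label{thm:lower}
For all sufficiently large $r$:
\begin{enumerate}[(i)]
\item if $0\le\eps\le1/48$, then $f(r,\eps)\ge 2^{\Omega(\min\{r,1/\eps\})}$;
\item if $\eps\le 1/(24\log r)$, then $f(r,\eps)\ge2^{\Omega(\sqrt r)}$;
\item if $\eps\le1/756$, then $f(r,\eps)\ge 2^{r^{1/O(\log^* r)}}$.
\end{enumerate}
\end{restatable}

Consequently
\[
f(r,0)=2^{\Theta(r)},\qquad\text{and}\qquad f(r,\eps)=2^{\Theta(\sqrt r)}\quad\text{for }\ \frac{\log r}{\sqrt r}\le\eps\le\frac1{24\log r}.
\]
Part (iii) shows that general matroids have no robust sparsifier of polynomial or quasi-polynomial size, even for a fixed constant ratio.

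Both proofs work with \emph{covers}, the dual objects of Edmonds' theorem: pairs of flats, one in each matroid, whose union contains the set under consideration. For the upper bound, we must show that every cover of $H$ extends cheaply to a cover of $V_A$. Suppose that every half of a set $Y$ has nearly the rank of $Y$ in both matroids. One flat of the cover contains half of $Y$, so that flat can absorb all of $Y$ at a small relative cost. We do not know which flat it is, so we try both and contract $Y$ accordingly. As in~\cite{HS24}, the set $Y$ is found by maximizing a density, but our density has a large power of the ranks in its denominator. If $Y$ has small ranks, we can discard some element without any loss. If it has large ranks, the branching makes fast progress. The two cases balance at $\sqrt r$.

For the lower bound we need a matroid analogue of Ruzsa--Szemer\'edi graphs. We want $T$ pairs of flats, each covering everything except its own private set of $c$ elements. The ratio $c/r$ then determines the approximation gap. A first construction has rank $O(\log T)$ and $c=1$. The main step is an amplification. We take a direct sum of many copies and lower its rank while keeping all the private sets independent. One round turns a gap of $1/s$ into a gap of $1/O(\log s)$, and it multiplies the rank by $O(\log T)$. A single round gives part (ii), and $O(\log^*T)$ rounds give part (iii).

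\paragraph*{Application to One-Way Communication}

Alice and Bob know the two matroids and receive disjoint sets $V_A,V_B\subseteq V$. Alice sends one message, after which Bob must output a large common independent subset of $V_A\cup V_B$. Sending a robust sparsifier is one possible protocol. Our lower bounds apply to all protocols.

\begin{restatable}{theorem}{commthm}\label{thm:comm}
There is a deterministic one-way protocol of ratio $1+\eps$ whose message consists of $2^{O(\sqrt r)}\cdot r^{O(1/\eps)}$ elements. Each lower bound of Theorem~\ref{thm:lower} also holds for the number of bits sent by a randomized one-way protocol that achieves ratio $1+\eps$ with probability at least $2/3$.
\end{restatable}

Bipartite matching and matroid intersection thus have the same one-way ratio at near-linear message size, but very different complexity near ratio $1$.

\paragraph*{Application to Single-Pass Streams}

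In an adversarially ordered stream, the greedy algorithm has ratio $2$ and stores at most $r$ elements. Assadi, Jiang, and Xiang~\cite{AJX1,AJX2} recently proved that this ratio is optimal for matching in near-linear space. Our sparsifier can be maintained online, which gives the following.

\begin{restatable}{theorem}{streamthm}\label{thm:stream}
There is a deterministic single-pass algorithm of ratio $1+\eps$ that stores $2^{O(\sqrt r)}\cdot r^{O(1/\eps)}$ elements, for any length and order of the stream. Each lower bound of Theorem~\ref{thm:lower} also holds for the number of bits of memory of a randomized single-pass algorithm that achieves ratio $1+\eps$ with probability at least $2/3$.
\end{restatable}

This algorithm uses exhaustive search. Our last result shows that exponentially many queries are unavoidable as soon as one beats the greedy algorithm or the sparsifier of~\cite{HS24}. Here a streaming algorithm may query and output only elements that it currently holds, a discarded element is lost, and all other memory is free.

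\begin{restatable}{theorem}{querythm}\label{thm:query}
For every $\eps>0$ there is $\gamma>0$ such that the following holds for all $r\ge1/\gamma$ and $n\ge r/\gamma$. Consider randomized algorithms that access two laminar matroids of rank at most $r$, on at most $n$ elements, through at most $2^{\gamma r}$ independence queries.
\begin{enumerate}[(i)]
\item If a single-pass algorithm holds at most $\gamma n$ elements, then on some input it achieves ratio $2-\eps$ with probability at most $1/5$.
\item If an algorithm queries only subsets of $V_A$ and selects at most $\gamma n$ elements, then on some input its output is a $(3/2-\eps)$-robust sparsifier with probability at most $1/5$.
\end{enumerate}
\end{restatable}

For $n=2^{o(r)}$ this covers every polynomial-time algorithm. Such an algorithm attains the ratios $2$ and $3/2+\eps$ with a number of elements linear in $r$, and any constant improvement forces it to keep $\Omega(n)$ elements.

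\begin{remark}
Two questions remain open. For a small constant $\eps$, our bounds $2^{r^{1/O(\log^*r)}}$ and $2^{O(\sqrt r)}$ do not match. And when the number of queries is unrestricted, we do not know whether polynomial size suffices for some ratio below $3/2$. We have not optimized the constant $756$.
\end{remark}

\paragraph*{Hidden Flats and Linking Systems}

Our constructions use several older ideas. Matroids with many prescribed sets of low rank were built by Balcan and Harvey~\cite{BH18} by truncating a system of constraints, and our first construction is in that spirit. The invariant that lets us iterate, inequality~\eqref{eq:link} below, is the submodular inequality of Schrijver's linking systems~\cite{Schrijver79}, required only up to a bounded depth. The passage from many covers to a communication bound follows Goel, Kapralov, and Khanna~\cite{GKK12}. In Theorem~\ref{thm:query}, a random set of low rank is hidden from the oracle as in~\cite{GHIM09,SF11}. The schedule of that construction plays the role of a \emph{blueprint} in the sense of~\cite{AJX1}, and the discovery that blueprints reach the ratio $2$ is due to~\cite{AJX2}. We give a self-contained version suited to laminar matroids.

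\paragraph*{Related Work}

Representative sets of exponential size for general matroids, and streaming algorithms whose memory is independent of the length of the stream, appear in the work of Huang and Ward~\cite{HW23} and of Feldman, Norouzi-Fard, Svensson, and Zenklusen~\cite{FNSZ22}. The latter paper also proves memory lower bounds that grow with the \emph{number} of matroids. Polynomial kernels for restricted classes of matroids are studied by Huang, Kakimura, Kobayashi, and Terao~\cite{HKKT26}. Dudeja and Grilnberger~\cite{DG26} extended the sparsifier of~\cite{HS24} to weighted instances.

Several passes remove the obstacle found here. The ratio $1+\eps$ is achievable in near-linear space with $O(\log n/\eps)$ passes, by the method of Quanrud~\cite{Quanrud24}, or with $O(1/\eps^2)$ passes, by the auction of Huang and Kobayashi~\cite{HK26}. In random-order streams, one pass and near-linear space give the ratio $3/2+\eps$ for matroid intersection~\cite{HS24} and $1+\eps$ for matching~\cite{FHM26}.

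\section{Covers and Irredundant Sets}\label{sec:covers}

We use standard matroid terminology~\cite{Schrijver03}. We write $\rnk_i$ and $\spn_i$ for the rank and span in $\M_i$, and $[T]$ for $\{1,\dots,T\}$. Both matroids have rank at most $r$. If only $\mu(V)\le r$ is known, one can truncate them to rank $r$ first.

A \emph{cover} of $X\subseteq V$ is a pair $(F_1,F_2)$, where $F_i$ is a flat of $\M_i$ and $X\subseteq F_1\cup F_2$. Its \emph{size} is $\rnk_1(F_1)+\rnk_2(F_2)$.

\begin{theorem}[Edmonds~\cite{Edmonds70}]\label{thm:edmonds}
For every $X\subseteq V$, the minimum size of a cover of $X$ is $\mu(X)$.
\end{theorem}

A \emph{context} is a pair $Z=(Z_1,Z_2)$ of subsets of $V$, which we think of as contracted in $\M_1$ and $\M_2$ respectively. Given a context, let $\rho_i(X)=\rnk_i(Z_i\cup X)-\rnk_i(Z_i)$.

\begin{definition}
An element $e\in X$ is \emph{redundant in $X$} for the context $Z$ if, for every partition $X\setminus\{e\}=X_1\cup X_2$, we have $e\in\spn_1(Z_1\cup X_1)\cup\spn_2(Z_2\cup X_2)$. The set $X$ is \emph{irredundant} if it has no redundant element.
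\end{definition}

\begin{proposition}\label{prop:redundant}
If $e$ is redundant in $X$ for $Z$, then every cover $(F_1,F_2)$ of $X\setminus\{e\}$ with $Z_1\subseteq F_1$ and $Z_2\subseteq F_2$ also covers $e$.
\end{proposition}

\begin{proof}
Let $X_1$ be the part of $X\setminus\{e\}$ that lies in $F_1$, and let $X_2$ be the rest.
\end{proof}

Subsets of an irredundant set are irredundant, and a nonempty irredundant set has $\rho_1,\rho_2\ge1$. The next bound is the usual branching argument behind representative sets.

\begin{proposition}\label{prop:irredundant}
If $X$ is irredundant with $\rho_1(X)\le a$ and $\rho_2(X)\le b$, then
\[|X|<\binom{a+b}{a}\le \exp(2\sqrt{ab}).\]
\end{proposition}

\begin{proof}
We use induction on $a+b$. The first inequality is clear if $X=\emptyset$, which includes the cases $a=0$ and $b=0$. Otherwise take $e\in X$ and a partition $X_1\cup X_2$ showing that $e$ is not redundant. Then $\rho_1(X_1)\le a-1$ and $\rho_2(X_2)\le b-1$, so
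\[|X|\le1+\left[\binom{a+b-1}{a-1}-1\right]+\left[\binom{a+b-1}{a}-1\right]=\binom{a+b}{a}-1.\]
For $a,b\ge1$, the second inequality follows from $\binom{a+b}{a}\le(1+b/a)^a(1+a/b)^b$ and $\ln(1+x)\le\sqrt x$.
\end{proof}

Deleting redundant elements one at a time in the context $(\emptyset,\emptyset)$ does not change the set of covers. With Theorem~\ref{thm:edmonds}, this recovers the known bound $f(r,0)\le4^r$.

\section{Robust Sparsifiers of Subexponential Size}\label{sec:upper}

\upperthm*

Algorithm~\ref{alg:tree} reads $V_A$ in any order and grows a binary tree. Each node has a context and a \emph{buffer} of elements. Once a node has children, its buffer stays in memory and no longer changes.

\begin{algorithm}[h]
\caption{Building a $(1+\eps)$-robust sparsifier of $V_A$}\label{alg:tree}
\begin{algorithmic}[1]
\State $p\gets\lceil1/\eps\rceil$, \quad $N\gets\lceil r^{2p}\exp(2\sqrt r)\rceil$
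\State create a root with context $(\emptyset,\emptyset)$ and an empty buffer
\For{each element $e\in V_A$}
  \For{each node $x$ that is a leaf when $e$ arrives, with context $Z$ and buffer $X$}
    \State add $e$ to $X$
    \While{some element is redundant in $X$ for $Z$}
      \State remove one such element from $X$
    \EndWhile
    \If{$|X|=N$}
      \State let $Y_x$ maximize $|Y|/(\rho_1(Y)\rho_2(Y))^p$ over the nonempty sets $Y\subseteq X$
      \State give $x$ two children with empty buffers and contexts $(Z_1\cup Y_x,Z_2)$, $(Z_1,Z_2\cup Y_x)$
    \EndIf
  \EndFor
\EndFor
\State \Return the union $H$ of the buffers of all nodes
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:size}
The tree always has fewer than $2\exp(2\sqrt r)$ nodes.
\end{lemma}

\begin{proof}
Consider an inner node $x$ with buffer $X$, and let $a=\rho_1(Y_x)$ and $b=\rho_2(Y_x)$ in its context. Comparing $Y_x$ with $X$ gives
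\[|Y_x|\ge\frac{|Y_x|}{(ab)^p}\ge\frac{N}{r^{2p}}\ge\exp(2\sqrt r).\]
As $Y_x$ is irredundant, Proposition~\ref{prop:irredundant} yields $ab\ge r$.

Give a node with context $Z$ the weight $\exp(-(\rnk_1(Z_1)+\rnk_2(Z_2))/\sqrt r)$. The total weight of the children of $x$, divided by the weight of $x$, is
\[\exp(-a/\sqrt r)+\exp(-b/\sqrt r)\le\frac1{1+a/\sqrt r}+\frac1{1+b/\sqrt r}\le1,\]
where the last step uses $ab\ge r$. The leaves therefore have total weight at most $1$. Each has weight at least $\exp(-2\sqrt r)$, so there are at most $\exp(2\sqrt r)$ leaves.
\end{proof}

\begin{lemma}\label{lem:extend}
For every cover $(F_1,F_2)$ of $H$, there is a cover $(F_1^*,F_2^*)$ of $V_A$ with $F_i\subseteq F_i^*$ and $\rnk_i(F_i^*)\le(1+\eps)\,\rnk_i(F_i)$ for $i=1,2$.
\end{lemma}

\begin{proof}
We walk down the final tree. At an inner node $x$ we have $Y_x\subseteq H\subseteq F_1\cup F_2$, so some $F_i$ contains at least half of $Y_x$. We move to the child in which $Y_x$ is added to $Z_i$. Let $\lambda=2^{-1/p}$. We claim that every context on this path satisfies
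\begin{equation}\label{eq:invariant}
\rnk_i(F_i\cup Z_i)\le\rnk_i(F_i)+(1-\lambda)\,\rnk_i(Z_i)\qquad(i=1,2).
\end{equation}
This is clear at the root. Suppose that $Y=Y_x$ is added to $Z_i$, and let $Y'=Y\cap F_i$. Since $|Y'|\ge|Y|/2$, the choice of $Y$ gives $\rho_1(Y')\rho_2(Y')\ge\lambda\,\rho_1(Y)\rho_2(Y)$. Neither rank of $Y'$ exceeds that of $Y$, so $\rho_i(Y')\ge\lambda\rho_i(Y)$. By submodularity,
\[\rnk_i(F_i\cup Z_i\cup Y)-\rnk_i(F_i\cup Z_i)\le\rho_i(Y)-\rho_i(Y')\le(1-\lambda)\rho_i(Y).\]
The rank of $Z_i$ grows by $\rho_i(Y)$, so~\eqref{eq:invariant} is preserved.

Let $Z$ be the context at the end of the path, and put $F_i^*=\spn_i(F_i\cup Z_i)$. From~\eqref{eq:invariant} and $\rnk_i(Z_i)\le\rnk_i(F_i^*)$ we get $\rnk_i(F_i^*)\le2^{1/p}\,\rnk_i(F_i)\le(1+\eps)\,\rnk_i(F_i)$.

It remains to see that $(F_1^*,F_2^*)$ covers $V_A$. When an element arrives, one node of the path is a leaf, and the element enters its buffer. Fix a node $x$ of the path. Its context is contained in $(F_1^*,F_2^*)$, and its final buffer is covered because it lies in $H$. Now consider the elements removed from this buffer, from the last to the first. Each was redundant in a set whose other elements were kept or removed later. By Proposition~\ref{prop:redundant} and induction, all of them are covered.
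\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:size}, $|H|\le2N\exp(2\sqrt r)=2^{O(\sqrt r)}r^{O(1/\eps)}$. Given $V_B$, take a cover of $H\cup V_B$ of size $\mu(H\cup V_B)$. Lemma~\ref{lem:extend} enlarges it to a cover of $V_A\cup V_B$ of size at most $(1+\eps)\mu(H\cup V_B)$, and Theorem~\ref{thm:edmonds} concludes the proof.
\end{proof}

\section{Matroids with Many Covers}\label{sec:lower}

Fix an integer $k\ge1$ and let $T=2^k$. We will build matroids with flats indexed by $j\in[T]$. To iterate the construction, we keep track of a function $h_J$ for each small set $J\subseteq[T]$. One should think of $h_J(X)$ as the rank of $X$ after contracting the intersection of the flats indexed by $J$. An extra index $\top$ stands for contracting nothing.

Let $\Lambda_s$ consist of $\top$ and of the subsets of $[T]$ of size at most $s$. We use the conventions $J\subseteq\top$, $J\cup\top=\top$ and $J\cap\top=J$, and we write $h_j$ for $h_{\{j\}}$.

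\begin{definition}\label{def:system}
A \emph{quotient system of depth $s$} on a set $U$ is a family of functions $h_J:2^U\to\mathbb{Z}_{\ge0}$, for $J\in\Lambda_s$, such that $h_\emptyset(X)=h_J(\emptyset)=0$, $h_\top(X)\le|X|$, and
\begin{equation}\label{eq:link}
h_J(X)+h_K(Y)\ge h_{J\cap K}(X\cup Y)+h_{J\cup K}(X\cap Y)
\end{equation}
for all $X,Y\subseteq U$ and all $J,K\in\Lambda_s$ with $J\cup K\in\Lambda_s$.
\end{definition}

\begin{proposition}\label{prop:system}
In a quotient system, $h_J(X)$ is nondecreasing in $X$ and in $J$, and $h_\top$ is the rank function of a matroid. Moreover, if $h_j(F)=0$, then $h_\top(F\cup O)-h_\top(F)\ge h_j(O)$ for every set $O$.
\end{proposition}

\begin{proof}
In~\eqref{eq:link}, taking $J=\emptyset$ and $X\subseteq Y$ gives monotonicity in the set. Taking $X=\emptyset$ and $J\subseteq K$ gives monotonicity in the index. Taking $J=K=\top$ shows that $h_\top$ is submodular, so it is a rank function. For the last statement, take $(J,X)=(\top,F\cup O)$ and $(K,Y)=(\{j\},F)$.
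\end{proof}

We use two operations on quotient systems. The first is a direct sum. For each summand $a$, every index $j\in[T]$ is declared \emph{in}, \emph{out} or \emph{split}. The $j$-th flat of the sum will contain, respectively, all of the summand, none of it, or the summand's own $j$-th flat.

\begin{lemma}\label{lem:sum}
Let $(h^a_J)$ be quotient systems of depth $d$ on disjoint sets $U_a$. Put $\pi_a(J)=\top$ if $J=\top$ or if $J$ contains an index that is out for $a$. Otherwise, let $\pi_a(J)$ be the set of indices of $J$ that are split for $a$. Then
\[g_J(X)=\sum_a h^a_{\pi_a(J)}(X\cap U_a)\]
is a quotient system of depth $d$. Moreover, $g_\top(X)-g_J(X)$ is at most the sum of $h^a_\top(U_a)$ over the summands $a$ with $\pi_a(J)\ne\top$.
\end{lemma}

\begin{proof}
We have $\pi_a(\emptyset)=\emptyset$, $\pi_a(J\cup K)=\pi_a(J)\cup\pi_a(K)$ and $\pi_a(J\cap K)\subseteq\pi_a(J)\cap\pi_a(K)$. Apply~\eqref{eq:link} to $\pi_a(J)$ and $\pi_a(K)$, use monotonicity in the index, and sum over $a$. The remaining statements are immediate.
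\end{proof}

The second operation lowers the rank to $3sc$ and leaves the functions $g_j$ unchanged up to the value $c$. It applies when contracting an intersection of more than $s$ flats has little effect.

\begin{lemma}\label{lem:compress}
Let $s,c\ge1$ be integers, and let $(g_J)$ be a quotient system of depth $2s$ on $U$ such that
\begin{equation}\label{eq:deep}
g_\top(X)\le g_J(X)+sc\qquad\text{for all $X\subseteq U$ and all $J\subseteq[T]$ with $s<|J|\le2s$.}
\end{equation}
Then there is a quotient system $(h_J)$ of depth $s$ on $U$ with $h_\top(U)\le3sc$ and $h_j=\min\{c,g_j\}$ for every $j\in[T]$.
\end{lemma}

\begin{proof}
Let $w(J)=c|J|$ for $J\subseteq[T]$, and let $w(\top)=3sc$. For $J\in\Lambda_s$ define
\[h_J(X)=\min\{w(J)-w(I)+g_I(X):\ I\in\Lambda_s,\ I\subseteq J\}.\]
These functions are nonnegative. The choice $I=J$ gives $h_J\le g_J$, and the choice $I=\emptyset$ gives $h_J\le w(J)$. For $J=\{j\}$ these are the only choices. So everything except~\eqref{eq:link} is clear.

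Let $J,K,J\cup K\in\Lambda_s$, and let $I$ and $I'$ attain the minima defining $h_J(X)$ and $h_K(Y)$. We have $w(J)+w(K)=w(J\cap K)+w(J\cup K)$, and the same identity for $I$ and $I'$. Since $I\cup I'\in\Lambda_{2s}$, we can apply~\eqref{eq:link} to $g$, which gives
\begin{align*}
h_J(X)+h_K(Y)\ge{}&\big[w(J\cap K)-w(I\cap I')+g_{I\cap I'}(X\cup Y)\big]\\
&+\big[w(J\cup K)-w(I\cup I')+g_{I\cup I'}(X\cap Y)\big].
\end{align*}
The first bracket is at least $h_{J\cap K}(X\cup Y)$. If $I\cup I'\in\Lambda_s$, the second is at least $h_{J\cup K}(X\cap Y)$. Otherwise $I\cup I'$ is a subset of $[T]$ with $s<|I\cup I'|\le2s$. As it is contained in $J\cup K\in\Lambda_s$, we must have $J\cup K=\top$. By~\eqref{eq:deep}, the second bracket is then at least
\[3sc-2sc+g_\top(X\cap Y)-sc=g_\top(X\cap Y)\ge h_\top(X\cap Y).\qedhere\]
\end{proof}

We now put two quotient systems on the same set, one for each matroid.

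\begin{definition}
An \emph{$(s,c)$-gadget} consists of two quotient systems $(h^1_J)$ and $(h^2_J)$ of depth $s$ on a set $U$, together with a partition $U=F^1_j\cup F^2_j\cup O_j$ for each $j\in[T]$, such that:
\begin{enumerate}[(i)]
\item $h^i_\top(U)\le3sc$ for $i=1,2$;
\item the sets $O_1,\dots,O_T$ are pairwise disjoint and have size $c$;
\item $h^i_j(F^i_j)=0$ and $h^i_j(O_j)=c$ for $i=1,2$ and all $j\in[T]$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:base}
There is a $(4k,1)$-gadget.
\end{lemma}

\begin{proof}
Let $s=4k$, $U=[T]$ and $O_j=\{j\}$. Independently for all $j$ and all $v\ne j$, put $v$ in $F_j^1$ or in $F_j^2$ with probability $1/2$ each. The probability that, for some $i$, some $s+1$ of the sets $F^i_j$ have $s+1$ common elements is at most $2\,T^{2(s+1)}2^{-(s+1)^2}<1$. Fix an outcome where this does not happen.

A single element carries a quotient system of any depth, with $h_\top(X)=|X|$ and $h_J=0$ for $J\ne\top$. For $i=1,2$, take the sum of these systems over $v\in U$, with $j$ in for $v$ if $v\in F_j^i$ and out otherwise. This gives $g^i_\top(X)=|X|$ and $g^i_J(X)=|X\setminus\bigcap_{j\in J}F^i_j|$, so~\eqref{eq:deep} holds with $c=1$. Also $g^i_j(F^i_j)=0$ and $g^i_j(O_j)=1$. Lemma~\ref{lem:compress} gives the gadget.
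\end{proof}

The next lemma is the amplification step.

\begin{lemma}\label{lem:step}
If there is an $(s',c')$-gadget with $s'\ge64$, then there is an $(s,c)$-gadget with $s=\lceil4\log(2s')\rceil$ and $sc\le32k\cdot s'c'$.
\end{lemma}

\begin{proof}
We have $s\ge28$ and $2s\le8\log s'+10\le s'$. Put
\[D=8k,\qquad t=\lceil3Ds'/s\rceil\le4Ds'/s,\qquad c=tc'.\]
Then $sc\le4Ds'c'=32k\cdot s'c'$. Take $3t$ disjoint copies of the given gadget. Independently for each $j\in[T]$, divide the copies uniformly at random into three groups $A^1_j,A^2_j,A^*_j$ of $t$ copies each. On side $i$, the index $j$ is in for the copies of $A_j^i$, out for those of $A_j^{3-i}$, and split for those of $A_j^*$.

Consider the event that, on some side, there are $s+1$ indices and $D$ copies such that none of these indices is out for any of these copies. A given set of $D$ copies avoids a random group of $t$ copies with probability at most $(2/3)^D$. Moreover $T=2^{D/8}$, and with $\mathrm{e}$ the base of the natural logarithm,
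\[\binom{3t}{D}\le\Big(\frac{3\mathrm{e}t}{D}\Big)^D\le\Big(\frac{12\mathrm{e}s'}{28}\Big)^D\le(2s')^D\le2^{sD/4}.\]
So the event has probability at most
\[2\,T^{s+1}\binom{3t}{D}\Big(\frac23\Big)^{D(s+1)}\le2\,\Big(2^{3/8}\cdot\frac23\Big)^{D(s+1)}\le2\cdot(0.87)^{8\cdot29}<1.\]
Fix an outcome where it does not happen.

Let $(g^i_J)$ be the sum of the copies on side $i$. Since $2s\le s'$, it is a quotient system of depth $2s$. If $s<|J|\le2s$, then fewer than $D$ copies have $\pi_a(J)\ne\top$. By Lemma~\ref{lem:sum},
\[g^i_\top(X)-g^i_J(X)\le D\cdot3s'c'\le stc'=sc,\]
which is~\eqref{eq:deep}.

Let $F^i_j$ consist of the whole copies in $A^i_j$ and of the sets $F^i_j$ of the copies in $A_j^*$. Let $O_j$ be the union of the sets $O_j$ of the copies in $A^*_j$. For each $j$ these three sets partition the ground set. The sets $O_j$ are pairwise disjoint and have size $tc'=c$. Checking copy by copy, $g^i_j(F^i_j)=0$ and $g^i_j(O_j)=tc'=c$. We conclude by applying Lemma~\ref{lem:compress} on each side.
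\end{proof}

We turn a gadget into an instance. The $64$ versions of each element will be needed only in Section~\ref{sec:comm}.

\begin{lemma}\label{lem:instance}
Given an $(s,c)$-gadget on $U$, there are two matroids of rank at most $6sc$ on a set $V\supseteq U\times[64]$, and sets $B_1,\dots,B_T\subseteq V\setminus(U\times[64])$, with the following property. Let $x\in[64]^U$, $A_x=\{(v,x_v):v\in U\}$, $j\in[T]$ and $\eps\le1/(12s)$. Then every common independent subset of $A_x\cup B_j$ of size at least $\mu(A_x\cup B_j)/(1+\eps)$ contains at least $c/2$ elements $(v,x_v)$ with $v\in O_j$.
\end{lemma}

\begin{proof}
Let $\mathcal N_i$ be the matroid with rank function $h^i_\top$. The set $V$ consists of $U\times[64]$ and two further copies $U^1,U^2$ of $U$. To define $\M_i$, make the $64$ versions of each $v$ and its copy in $U^i$ parallel to $v$ in $\mathcal N_i$. Then add, as a direct summand, the matroid on $U^{3-i}$ whose independent sets are the sets of size at most $3sc$. The rank of $\M_i$ is at most $6sc$.

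Choose a base of $F^i_j$ in $\mathcal N_i$, and let $B^i_j$ be its copy in $U^i$. Put $B_j=B_j^1\cup B_j^2$ and $b=|B_j|$. By Proposition~\ref{prop:system}, the chosen base of $F_j^i$ together with $O_j$ is independent in $\mathcal N_i$. Hence $b+c\le6sc$, and $B_j\cup\{(v,x_v):v\in O_j\}$ is a common independent set of size $b+c$.

Every other element of $A_x$ is spanned by $B^1_j$ in $\M_1$ or by $B^2_j$ in $\M_2$. So a common independent subset of $A_x\cup B_j$ has at most $b$ elements outside $O_j\times[64]$. Finally, $(b+c)/(1+\eps)\ge b+c-6sc\,\eps\ge b+c/2$.
\end{proof}

\lowerthm*

\begin{proof}
In Lemma~\ref{lem:instance}, a $(1+\eps)$-robust sparsifier of $A_x$ must meet each of the $T$ disjoint sets $O_j\times[64]$. An $(s,c)$-gadget therefore shows that
\begin{equation}\label{eq:gadget}
f(r,\eps)\ge2^k\qquad\text{whenever } r\ge6sc\text{ and }\eps\le1/(12s).
\end{equation}
Lemma~\ref{lem:base} followed by $\ell-1$ applications of Lemma~\ref{lem:step} gives a gadget with $6sc\le(32k)^\ell$.

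For (i), use Lemma~\ref{lem:base} alone, with $k=\lfloor\min\{r/24,1/(48\eps)\}\rfloor$.

For (ii), take $k=\lfloor\sqrt r/32\rfloor\ge16$ and $\ell=2$. Then $s=\lceil4\log(8k)\rceil\le2\log r$.

For (iii), the nondecreasing map $s\mapsto\lceil4\log(2s)\rceil$ takes $4r$ below $64$ in $\ell-1$ steps, for some $\ell=O(\log^*r)$. Let $k=\lfloor r^{1/\ell}/32\rfloor$. Starting from depth $4k\le4r$, at most $\ell-1$ applications of Lemma~\ref{lem:step} give a gadget with $s\le63$ and $6sc\le r$. Now~\eqref{eq:gadget} applies to every $\eps\le1/756$.
\end{proof}

\section{Application to One-Way Communication}\label{sec:comm}

\commthm*

\begin{proof}
For the protocol, Alice sends the output $H$ of Algorithm~\ref{alg:tree}, and Bob solves the problem on $H\cup V_B$.

For the lower bounds, it suffices to prove the analogue of~\eqref{eq:gadget} for the number of bits. In the matroids of Lemma~\ref{lem:instance}, give Alice $A_x$ and Bob $B_j$, where $x$ and $j$ are uniform and independent. Fix the random bits of the protocol so that it succeeds with probability at least $2/3$ over $x$ and $j$. Let $\Pi$ be the message, $X_j$ the restriction of $x$ to $O_j$, and $q_j$ the success probability given $j$.

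For a fixed $j$, the output is a function of $\Pi$. If the protocol succeeds, the output gives the correct values of at least $c/2$ coordinates of $X_j$, which leaves at most $64^{c/2}$ possibilities for $X_j$. Conditioning on the indicator of success, we get
\[\mathbb H(X_j\mid\Pi)\le1+q_j\cdot3c+(1-q_j)\cdot6c,\]
so the mutual information satisfies $\mathbb I(X_j;\Pi)\ge3cq_j-1$. The variables $X_j$ are independent, because the sets $O_j$ are disjoint. Therefore
\[\mathbb H(\Pi)\ge\sum_{j=1}^T\mathbb I(X_j;\Pi)\ge T(2c-1)\ge2^k.\qedhere\]
\end{proof}

\section{Application to Single-Pass Streams}\label{sec:stream}

\streamthm*

\begin{proof}
Algorithm~\ref{alg:tree} makes one pass. Every context consists of elements of the buffers, so it queries only stored elements, and Lemma~\ref{lem:size} bounds their number at all times. At the end we solve the problem on $H$ and apply Definition~\ref{def:robust} with $V_B=\emptyset$. For the lower bounds, Alice runs the streaming algorithm on $V_A$ and sends its memory to Bob, so Theorem~\ref{thm:comm} applies.
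\end{proof}

The rest of this section proves Theorem~\ref{thm:query}. The construction uses constants $q\ge2$, $L\ge1$, $P\ge L$ and $\delta\le1/L$, where $q,L,P$ and $1/\delta$ are integers. It also uses a multiple $K$ of $2^L/\delta$ and a block size $N$.

\paragraph*{The matroids}
A \emph{class} $\omega$ is a starting time $t_0\in[P]$ together with a sequence of $d(\omega)$ signs $\pm1$. Its \emph{level} is $1$ plus the sum of its signs, and its \emph{time} is $t_0+d(\omega)$. Its \emph{mass} and \emph{capacity} are the integers
\[m(\omega)=K2^{-d(\omega)},\qquad\capa(\omega)=(1+\delta\, d(\omega))\,m(\omega)\le2K.\]
The classes form $P$ binary trees whose roots have no signs. A class is a leaf if its level is $0$ or $q$, or if $d(\omega)=L$. Otherwise it has two children, obtained by appending a sign. A leaf is \emph{low} if its level is $0$, and \emph{high} otherwise. Let $b$ be the total mass of the high leaves.

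On each side $i\in\{1,2\}$, an element is assigned at most one leaf, and it \emph{lies in} that leaf and in all its ancestors. A set is independent in $\M_i$ if, on side $i$, at most $\capa(\omega)$ of its elements lie in each class $\omega$. Both matroids are laminar.

The \emph{summit} of a low leaf is its ancestor of maximum level, the earliest one in case of a tie. A \emph{pairing} is a list of ordered pairs of low leaves with two properties. First, the two summits in each pair have the same time, called the time of the pair, and their levels add up to $q$. Second, each leaf $\lambda$ occurs at most $m(\lambda)$ times in each coordinate. The following count is proved in Appendix~\ref{app:proofs}.

\begin{restatable}{lemma}{pairinglemma}\label{lem:pairing}
We always have $b\ge PK/q$. For every $\eta>0$ there are $q,L,P$ such that, for every multiple $K$ of $2^L$, some pairing with times in $[P]$ has $u\ge(1-\eta)\cdot2b$ pairs. For $q=2$ and $L=P=1$, there is such a pairing with $u=b$ pairs.
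\end{restatable}

\paragraph*{The stream}
Fix a pairing with $u$ pairs. The stream has phases $1,\dots,P$. In phase $t$, each pair $(\lambda_1,\lambda_2)$ of time $t$ contributes a block of $N$ elements. One element of the block, chosen uniformly and independently of the other blocks, is \emph{special} and gets the leaves $\lambda_1$ and $\lambda_2$. The others are \emph{decoys}.

Every element $e$ of the block has independent uniform signs $\xi_t(e),\xi_{t+1}(e),\dots$. If $e$ is a decoy, its leaf on side $1$ is found by descending from the summit of $\lambda_1$, using the sign $\xi_\tau(e)$ to go from time $\tau$ to time $\tau+1$. Its leaf on side $2$ is found by descending from the summit of $\lambda_2$ with the signs $-\xi_\tau(e)$. As long as both descents continue, their levels add up to $q$. So the two leaves of a decoy cannot both be low.

After phase $P$ come $2b$ \emph{final} elements. For each side and each high leaf $\lambda$, there are $m(\lambda)$ of them, with leaf $\lambda$ on that side and no leaf on the other. Each matroid has rank at most $PK+b\le2PK$.

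\begin{claim}\label{claim:gap}
The optimum is at least $u+2b$. A common independent set contains at most $2b(1+\delta L)$ elements that are not special.
\end{claim}

\begin{proof}
The special and final elements together put at most $m(\lambda)$ elements in each leaf $\lambda$ on each side. Masses add up along the trees, so this set respects all capacities. Every non-special element lies in a high leaf on some side, and the high leaves of one side have total capacity at most $(1+\delta L)b$.
\end{proof}

Let $\Delta=\delta K2^{-L}$. We show that an algorithm with few queries cannot recognize the special elements in time.

\begin{lemma}\label{lem:hidden}
Consider a deterministic algorithm that makes at most $Q$ queries and holds at most $S$ elements at the end of each phase. Suppose that
\begin{equation}\label{eq:conditions}
\frac{PS}{N}\le\frac{\Delta}{40},\qquad\frac{2K}{N}\le\frac\Delta4,\qquad Q\cdot P2^{L+2}\exp\Big(-\frac{\Delta^2}{16K}\Big)\le\frac1{10}.
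\end{equation}
Then, with probability at least $4/5$, it holds at most $\Delta/4$ special elements at the end of phase $P$.
\end{lemma}

\begin{proof}
In the \emph{ideal run}, queries made during phase $t$ are answered by checking only the classes of time at most $t$. All elements of a block of phase $t$ lie in the same such classes. Hence the ideal run, up to the end of phase $t$, is determined by the special positions of earlier phases and by the signs $\xi_\tau$ with $\tau<t$.

In particular, the set held at the end of phase $t$ is independent of the special positions of that phase. It therefore contains at most $S/N$ of these special elements in expectation. Let $W$ be the total number of special elements held at the end of their own phase in the ideal run. By Markov's inequality and~\eqref{eq:conditions}, $W\le\Delta/4$ with probability at least $9/10$.

We now compare the ideal answers with the true ones. An ideal answer ``dependent'' is always true. So consider a query $X$ to $\M_i$ in phase $t$ of the ideal run that is answered ``independent'', and condition on the special positions of earlier phases and on the signs $\xi_\tau$ with $\tau<t$. Let $\omega'$ be a class of time greater than $t$. If its root also has time greater than $t$, then no element of $X$ lies in it. Otherwise let $\omega$ be its ancestor of time $t$, and let $X_\omega$ be the set of elements of $X$ that lie in $\omega$ on side $i$. This set is fixed by the conditioning, and $|X_\omega|\le\capa(\omega)\le2K$.

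The number of elements of $X$ in $\omega'$ is at most $W+R+R'$. Here $R$ counts the special elements of phase $t$ in $X_\omega$, and $R'$ counts the elements of $X_\omega$ whose signs, as used on side $i$, lead from $\omega$ to $\omega'$. Each of $R$ and $R'$ is a sum of at most $2K$ independent indicators: one per block for $R$, and one per element for $R'$. With $d=d(\omega')-d(\omega)\ge1$, we have
\[\mathbb E[R]\le\frac{2K}{N}\le\frac\Delta4,\qquad\mathbb E[R']\le2^{-d}\capa(\omega)=\capa(\omega')-\delta d\,m(\omega')\le\capa(\omega')-\Delta.\]
By Hoeffding's inequality, each of the two exceeds its mean by more than $\Delta/4$ with probability at most $\exp(-\Delta^2/(16K))$. If neither does and $W\le\Delta/4$, then $W+R+R'\le\capa(\omega')$.

There are at most $P2^{L+1}$ classes. By a union bound and~\eqref{eq:conditions}, with probability at least $4/5$ we have $W\le\Delta/4$ and all ideal answers are true. The real run then coincides with the ideal one.
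\end{proof}

\querythm*

\begin{proof}
For (i), take $q,L,P$ and the pairing from Lemma~\ref{lem:pairing}, with $\eta=\eps/2$. For (ii), take $q=2$ and $L=P=1$. In that case $V_A$ is the single phase and $V_B$ is the set of final elements. Note that Lemma~\ref{lem:hidden} does not limit the number of elements held during a phase.

Let $\delta$ be a small constant, to be fixed below. Let $K$ be the largest multiple of $2^L/\delta$ with $2PK\le r$, and let $N=\lfloor(n-2b)/u\rfloor$. The instance has rank at most $r$ and at most $n$ elements. If $\gamma$ is small enough, then $K\ge r/(4P)$ and $N\ge n/(2r)\ge1/(2\gamma)$, because $u\le r$ and $2b\le r$. For $S=\gamma n$ this gives $PS/N\le8P^2\gamma K$. Also $\Delta$ and $\Delta^2/K$ are at least constant multiples of $r$. So all three conditions in~\eqref{eq:conditions} hold with $Q=2^{\gamma r}$ when $\gamma$ is small enough in terms of $L,P$ and $\delta$.

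Fix the random bits of the algorithm. By Lemma~\ref{lem:hidden} and Claim~\ref{claim:gap}, with probability at least $4/5$ every common independent set formed from the kept elements and the final elements has size at most
\[2b(1+\delta L)+\Delta/4\le2b\,(1+\delta L+\delta q),\]
where we used $\Delta\le\delta K\le\delta qb$. The optimum is at least $(2-\eps/2)\cdot2b$ in case (i), and at least $(3/2)\cdot2b$ in case (ii). For small enough $\delta$, the ratio thus exceeds $2-\eps$ and $3/2-\eps$ respectively. Averaging over the random bits gives an input on which the algorithm fails with probability at least $4/5$.
\end{proof}

\appendix

\section{Deferred Proofs}\label{app:proofs}

\pairinglemma*

\begin{proof}
The mass of a leaf, divided by $K$, is the probability that a simple random walk follows its signs. The walk starts at $1$ and stops at $0$, at $q$, or after $L$ steps. For $1\le i\le q-1$, let $p_i$ be the probability that it stops at $0$ with maximum level $i$. A walk started at $1$ reaches $i$ before $0$ with probability $1/i$. So, as $L\to\infty$, the value $p_i$ increases to $1/i-1/(i+1)$. It follows that $b=PK(1-\sum_ip_i)$ is at least $PK/q$, and that $b/(PK)$ tends to $1/q$.

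A summit has between $0$ and $L-1$ signs. Hence, for $L\le t\le P$, every sign sequence of a low leaf has exactly one starting time in $[P]$ that puts its summit at time $t$. The low leaves whose summit has time $t$ and level $i$ therefore have total mass $Kp_i$. For each such $t$ and each $i$, we can form $K\min\{p_i,p_{q-i}\}$ pairs whose summits have time $t$ and levels $i$ and $q-i$. This gives a pairing with
\[u=(P-L+1)\,K\sum_{i=1}^{q-1}\min\{p_i,p_{q-i}\}.\]
For $q=2$ and $L=P=1$, we have $p_1=1/2$ and $u=b=K/2$. For odd $q$, as $L\to\infty$ the sum tends to
\[2\sum_{i=(q+1)/2}^{q-1}\Big(\frac1i-\frac1{i+1}\Big)=\frac2q\cdot\frac{q-1}{q+1}.\]
Choosing first an odd $q$, then $L$, and then $P$ large enough makes $u/(2b)\ge1-\eta$.
\end{proof}

\end{document}
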